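\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\canarrow}{\xrightarrow{\mathrm{can}}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bfg}{\mathbf{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{A short proof of the canonical Ramsey theorem in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alvarado, Kohayakawa, Morris and Mota proved that for
$p=\omega(n^{-1+1/(2k-1)}\log n)$, asymptotically almost surely every edge
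colouring of $\bfg(n,p)$ contains a monochromatic $C_{2k}$, a rainbow $C_{2k}$,
or all lexicographic patterns of $C_{2k}$. We give a short proof that relies only
on the Erd\H{o}s--Rado theorem and Chernoff's inequality. It removes the
logarithmic factor and applies to every graph $H$ containing a cycle, as soon as
$p\geq Cn^{-1/m_2(H)}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Ramsey theory asks which structures survive an arbitrary colouring of a large
host. If the edges of a graph may receive any number of colours, then
monochromatic subgraphs are easily avoided, and one has to allow two further
patterns.

\begin{definition}[Canonical copies]\label{def:canonical}
Let $\sigma$ be an ordering of the vertices of a graph $H$. A copy of $H$ with an
edge colouring $\chi$ is \emph{canonical with respect to $\sigma$} if it is
\begin{enumerate}[{\rm(i)}]
\item \emph{monochromatic}, that is, $\chi$ is constant on its edges; or
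\item \emph{rainbow}, that is, $\chi$ is injective on its edges; or
\item \emph{lexicographic}, that is, for some injection $\phi\colon V(H)\to\NN$,
each edge $uv$ with $u<_\sigma v$ has colour $\phi(u)$.
\end{enumerate}
\end{definition}

\begin{definition}[The canonical Ramsey property]
We write $G\canarrow H$ if, whichever colouring $\chi\colon E(G)\to\NN$ and
ordering $\sigma$ of $V(H)$ are given, some copy of $H$ in $G$ is canonical with
respect to $\sigma$.
\end{definition}

Erd\H{o}s and Rado~\cite{ER50} showed that any edge colouring of a large enough
complete graph contains a $K_{v(H)}$ that is canonical with respect to some
ordering of its vertices. Placing $H$ in this clique so that $\sigma$ matches that
ordering gives the following.

\begin{theorem}[Erd\H{o}s--Rado~\cite{ER50}]\label{thm:ER}
For every graph $H$ there is $R\in\NN$ with $K_R\canarrow H$.
\end{theorem}

\subsection{Ramsey properties of random graphs}
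With boundedly many colours, the complete host graph can be replaced by a sparse
binomial random graph $\bfg(n,p)$. The relevant parameter is
\[
m_2(H):=\max\left\{\tfrac{e(F)-1}{v(F)-2}:F\subseteq H,\ v(F)\geq3\right\}.
\]
An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability
tends to $1$ as $n\to\infty$.

\begin{theorem}[R\"odl--Ruci\'nski~\cite{RR93,RR95}]\label{thm:RR}
For every graph $H$ containing a cycle and every $r\geq2$ there are $c,C>0$ with
the following property. If $p\geq Cn^{-1/m_2(H)}$, then a.a.s.\ every
$r$-colouring of the edges of $\bfg(n,p)$ has a monochromatic copy of $H$. If
$p\leq cn^{-1/m_2(H)}$, then a.a.s.\ some $r$-colouring has none.
\end{theorem}

\subsection{The canonical Ramsey property in random graphs}
Alvarado, Kohayakawa, Morris and Mota obtained a canonical counterpart of
Theorem~\ref{thm:RR} for even cycles.

\begin{theorem}[Alvarado--Kohayakawa--Morris--Mota~\cite{AKMM-cycles}]
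\label{thm:cycles}
For every integer $k\geq2$ and $p=\omega(n^{-1+1/(2k-1)}\log n)$, a.a.s.\
$\bfg(n,p)\canarrow C_{2k}$.
\end{theorem}

The purpose of this paper is to give a simple proof of Theorem~\ref{thm:cycles}.
The argument uses no special feature of even cycles and loses no logarithm, so we
present it in the following stronger form.

\begin{theorem}\label{thm:main}
For every graph $H$ containing a cycle there is $C>0$ such that if
$p\geq Cn^{-1/m_2(H)}$, then a.a.s.\
\[
\bfg(n,p)\canarrow H.
\]
\end{theorem}

Since $1/m_2(C_{2k})=1-1/(2k-1)$, Theorem~\ref{thm:cycles} follows by taking
$H=C_{2k}$.

\begin{remark}
Suppose that $H$ contains a cycle and has at least four edges. Then $V(H)$ can be
ordered so that three vertices each have a later neighbour: follow a cycle of
length at least four, or list a non-isolated vertex outside a triangle and then
the triangle. For such an ordering, the only canonical copies in a $2$-colouring
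are monochromatic. Hence, by Theorems~\ref{thm:RR} and~\ref{thm:main}, the
threshold for $\bfg(n,p)\canarrow H$ is $n^{-1/m_2(H)}$, as predicted
in~\cite{AKMM-cycles,AKMM-lists}.
\end{remark}

\subsection{Related works}
Kam\v{c}ev and Schacht~\cite{KS} proved Theorem~\ref{thm:main} for cliques, by
means of the transference principle of Conlon and Gowers~\cite{CG16}. As explained
in~\cite{AKMM-cycles}, their method extends to strictly balanced graphs, but then
yields only some of the lexicographic patterns, and so it does not directly give
Theorem~\ref{thm:cycles}. In~\cite{AKMM-lists}, Alvarado, Kohayakawa, Morris and
Mota treated all $H$ under the restriction that each edge takes its colour from a
bounded list fixed in advance. Their proof builds on that of Nenadov and
Steger~\cite{NS16} for Theorem~\ref{thm:RR}, which uses hypergraph
containers~\cite{BMS15,ST15}.

The only earlier proof of Theorem~\ref{thm:cycles} that we know of is the original
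one. It combines the list theorem with a two-round exposure, a layered
construction of rainbow paths, the Tur\'an theorem for even cycles in random
graphs~\cite{HKL95}, and a count of oriented cycles that rests on sparse
regularity and the counting version of the K{\L}R conjecture~\cite{CGSS14}.

\subsection{Proof components}
We use none of these results: apart from Theorem~\ref{thm:ER} and Chernoff's
inequality, everything needed for Theorem~\ref{thm:main} is proved below. The new
idea is to record the colour of an edge only approximately, by its position among
the \emph{quantiles} of the colours seen at its two ends. This leaves boundedly
many possibilities for each edge. A maximality argument then reduces the problem
to Theorem~\ref{thm:ER}, and the three canonical patterns never have to be
treated separately.

The other ideas come from earlier work. The overall scheme is that
of~\cite{NS16,AKMM-lists}. Our container lemma is a variant of one due to Campos
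and Samotij~\cite[Theorem~B]{CS}, and we include its half-page proof. The sampling
step in Section~\ref{sec:spread} adapts the usual way of finding rainbow cliques
in locally bounded colourings~\cite{LR95,AJMP03}, which also appears in~\cite{KS}.

\subsubsection*{Organisation}
Section~\ref{sec:prelims} fixes notation and constants. In
Section~\ref{sec:overview} we describe the encoding of colourings and deduce
Theorem~\ref{thm:main} from two lemmas, which are proved in
Sections~\ref{sec:containers} and~\ref{sec:spread}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
Host graphs have vertex set $[n]$, and a \emph{pair} is an edge of $K_n$.
An \emph{interval} is a non-empty set of consecutive integers, and it is
\emph{wide} if it has at least two elements. For a finite set $W$, we write $W_q$
for the random subset containing each element independently with probability $q$.
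A set of vertices of a hypergraph $\cH$ is \emph{independent} if it contains no
hyperedge, and $\nu(W)=\nu_{\cH}(W)$ is the largest number of pairwise disjoint
hyperedges contained in $W$. Hyperedges are always non-empty.

\subsection{Constants}
From now on we fix a graph $H$ on $h$ vertices that contains a cycle, and assume
that $n$ is large in terms of $H$. As there are only $h!$ orderings of $V(H)$, it
suffices to prove Theorem~\ref{thm:main} for one arbitrary ordering $\sigma$,
which we fix and no longer mention. Take $R$ from Theorem~\ref{thm:ER} and set
\[
\eps:=\frac1{2R^4},\qquad t:=\frac8{\eps^2}\in\NN,\qquad q:=n^{-1/m_2(H)}.
\]
We have $q=o(1)$, and $n\log n=o(qn^2)$ because $m_2(H)>1$. By the definition of
$m_2(H)$,
\begin{equation}\label{eq:m2}
n^{v(F)}q^{e(F)}\geq qn^2\qquad\text{for all $F\subseteq H$ with $e(F)\geq1$.}
\end{equation}
Whether a copy of $H$ is canonical depends only on which of its edges have equal
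colours. In particular, we may assume that all colourings take values in $[n^2]$.

\subsection{Concentration}
We use Chernoff's inequality (see~\cite[Theorem~2.1]{JLR00}) in the following
form. If $X$ is binomial with mean $\lambda$, then
\begin{equation}\label{eq:chernoff}
\Pr[X\leq\lambda/2]\leq\exp(-\lambda/8)\qquad\text{and}\qquad
\Pr[X\geq2\lambda]\leq\exp(-\lambda/3).
\end{equation}

\section{Proof overview}\label{sec:overview}

Nenadov and Steger~\cite{NS16} view an $r$-coloured graph with no monochromatic
$H$ as an independent set in a hypergraph on $E(K_n)\times[r]$. A small part of
this set determines $\Omega(n^2)$ pairs that the graph has to avoid, and this is
so unlikely for $\bfg(n,p)$ that a union bound succeeds. For this to work, the
hypergraph must have $O(n^2)$ vertices. We achieve that for arbitrary colourings
by grouping the colours into boundedly many intervals, separately at each vertex.

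\begin{definition}[Frames and cells]\label{def:frame}
A \emph{frame} is a sequence $\cP=(\cP_v)_{v\in[n]}$ of partitions of $[n^2]$,
each into at most $2t$ intervals. A \emph{cell over the pair $uv$} is a tuple
$(uv,L)$, where $L=J\cap J'\neq\emptyset$ for some $J\in\cP_u$ and $J'\in\cP_v$.
\end{definition}

A partition into intervals is determined by their minima. Hence there are at most
$n^{4tn}$ frames, few enough to be included in the union bound. For the same
reason, the cells over a given pair partition $[n^2]$ into at most $4t$ intervals,
so a frame has at most $2tn^2$ cells.

\begin{lemma}[Quantiles]\label{lem:frame}
For every graph $G$ on $[n]$ and every $\chi\colon E(G)\to[n^2]$ there is a frame
$\cP$ such that, for each vertex $v$ and each wide $J\in\cP_v$, at most $d_G(v)/t$
edges at $v$ have their colour in $J$.
\end{lemma}

\begin{proof}
List the edges at $v$ in non-decreasing order of colour, let
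$m:=\lfloor d_G(v)/t\rfloor+1$, and mark the colours of the edges in positions
$m,2m,\dots$. Fewer than $t$ colours are marked. Let $\cP_v$ consist of the marked
colours, as singletons, and the maximal intervals of unmarked colours. The edges
with colour in a wide $J\in\cP_v$ occupy consecutive positions, none divisible by
$m$, so there are at most $m-1$ of them.
\end{proof}

\begin{definition}[The hypergraph of a frame]\label{def:hypergraph}
The vertices of $\cH_\cP$ are the cells of $\cP$. Its hyperedges are the sets of
cells $\{(e,L_e):e\in E(H')\}$, where $H'$ is a copy of $H$ in $K_n$ that is
canonical under \emph{every} colouring giving each $e\in E(H')$ a colour
from~$L_e$.
\end{definition}

A colouring with no canonical copy of $H$ gives an independent set in $\cH_\cP$.
The first of our two lemmas, which holds for any hypergraph, places such a set in
a container $f(S)$ that is determined by a small subset $S$.

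\begin{lemma}[Containers]\label{lem:containers}
Let $\cH$ be a hypergraph on a finite set $V$, and let $0<q\leq1/2$ and
$0<\delta<1$. One can assign a set $f(S)\subseteq V$ to every independent set $S$
so that
\begin{enumerate}[{\rm(a)}]
\item\label{item:cover} every independent set $I$ has a subset $S$ with
$|S|\leq2q|V|/\delta$ and $I\subseteq f(S)$;
\item\label{item:sparse} $\Ex[\nu(f(S)_q)]\leq\delta q|V|$ for every independent
set $S$.
\end{enumerate}
\end{lemma}

We would like to choose from a container one cell over each pair and apply
Theorem~\ref{thm:ER}. Two cells tell us whether their pairs have equal colours,
unless their intervals meet and one of them is wide. The next condition makes this
situation rare.

\begin{definition}[Spread sets]\label{def:spread}
Let $A$ be a set of cells of a frame $\cP$. For $v\in[n]$ and $J\in\cP_v$, the
\emph{load} of $(v,J)$ is the number of cells $(vw,L)\in A$ such that $L$ is wide
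and $L\subseteq J$. We call $A$ \emph{spread} if it has at most one cell over each
pair and every load is at most $\lceil\eps n\rceil$. We write $U(A)$ for the set
of pairs over which $A$ has no cell.
\end{definition}

\begin{lemma}[Supersaturation]\label{lem:spread}
There is $\beta=\beta(H)\in(0,1)$ such that the following holds for all large $n$.
If $A$ is a spread set of cells of a frame $\cP$ and $|U(A)|\leq\eps n^2$, then
$\Ex[\nu(A_q)]\geq\beta qn^2$ in $\cH_\cP$.
\end{lemma}

By these two lemmas, every spread subset of a container misses many pairs. The
point of the proof below is that a \emph{maximal} spread subset misses few edges
of the coloured graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\beta$ from Lemma~\ref{lem:spread}, and set $\delta:=\beta/(4t)$ and
$M:=4tqn^2/\delta$. Let $p\geq Cq$, where $C=C(H)\geq1$ is chosen below.

For each frame $\cP$, apply Lemma~\ref{lem:containers} to $\cH_\cP$, which has at
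most $2tn^2$ vertices. For each independent set $S$ of $\cH_\cP$, fix an
inclusion-maximal spread set $A=A(\cP,S)\subseteq f(S)$ and put $U(\cP,S):=U(A)$.
These choices do not involve the random graph. Since
\[
\Ex[\nu(A_q)]\leq\Ex[\nu(f(S)_q)]\leq2\delta tqn^2<\beta qn^2,
\]
Lemma~\ref{lem:spread} gives
\begin{equation}\label{eq:U}
|U(\cP,S)|>\eps n^2.
\end{equation}
Call $(\cP,S)$ \emph{admissible} if $S$ is independent in $\cH_\cP$ and consists
of at most $M$ cells, lying over distinct pairs. Denote the set of these pairs by
$E(S)$.

\begin{claim}\label{clm:witness}
Let $G$ be a graph on $[n]$ with $e(G)\leq pn^2$ that has a colouring $\chi$ with
no canonical copy of $H$. Then there is an admissible $(\cP,S)$ such that
\begin{equation}\label{eq:witness}
E(S)\subseteq E(G)\qquad\text{and}\qquad|E(G)\cap U(\cP,S)|\leq\eps pn^2/4.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:witness}]
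Let $\cP$ be the frame given by Lemma~\ref{lem:frame}, and let $I$ be the set of
cells $(e,L)$ with $e\in E(G)$ and $\chi(e)\in L$. Then $I$ has exactly one cell
over each edge of $G$, and it is independent by Definition~\ref{def:hypergraph}.
Take $S\subseteq I\subseteq f(S)$ as in Lemma~\ref{lem:containers}\,\ref{item:cover}.
Then $(\cP,S)$ is admissible and $E(S)\subseteq E(G)$.

Let $A=A(\cP,S)$, and say that $J\in\cP_v$ is \emph{full at $v$} if the load of
$(v,J)$ in $A$ equals $\lceil\eps n\rceil$. A full interval contains a wide
interval and so is wide. The loads at $v$ sum to less than $n$, so at most
$1/\eps$ intervals are full at $v$.

Now let $uv\in E(G)\cap U(A)$, and let $J\in\cP_u$ and $J'\in\cP_v$ be the
intervals containing $\chi(uv)$. The cell $(uv,J\cap J')$ lies in
$I\subseteq f(S)$, and $A$ has no cell over $uv$. By maximality, adding this cell
to $A$ makes some load too large, so $J$ is full at $u$ or $J'$ is full at $v$.
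Thus every edge in $E(G)\cap U(A)$ has its colour in an interval that is full at
one of its ends. By the choice of $\cP$,
\[
|E(G)\cap U(A)|\leq\sum_{v\in[n]}\frac1\eps\cdot\frac{d_G(v)}t
\leq\frac{2pn^2}{\eps t}=\frac{\eps pn^2}4.\qedhere
\]
\end{proof}

By~\eqref{eq:chernoff}, a.a.s.\ $\bfg\sim\bfg(n,p)$ has at most $pn^2$ edges. It
remains to show that a.a.s.\ $\bfg$ satisfies~\eqref{eq:witness} for no admissible
$(\cP,S)$. Fix an admissible $(\cP,S)$. By~\eqref{eq:U} and $M=o(n^2)$, the set
$U(\cP,S)\setminus E(S)$ has at least $\eps n^2/2$ pairs, and these appear in
$\bfg$ independently of the pairs in $E(S)$. By~\eqref{eq:chernoff}, the
probability of~\eqref{eq:witness} is therefore at most
$p^{|S|}\exp(-\eps pn^2/16)$.

Write $x:=p/q\geq C$. For a fixed frame $\cP$, summing over the $S$ with $(\cP,S)$
admissible gives
\[
\sum_Sp^{|S|}\leq x^M\sum_Sq^{|S|}\leq x^M(1+q)^{2tn^2}
\leq\exp\left(\frac{4t\delta^{-1}\log x+2t}{x}\,pn^2\right)
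\leq\exp\left(\frac{\eps pn^2}{32}\right),
\]
where the last step holds for all $x\geq C$ if $C$ is large enough. So the
probability that~\eqref{eq:witness} holds for some admissible $(\cP,S)$ is at most
$n^{4tn}\exp(-\eps pn^2/32)$. This is $o(1)$, as $n\log n=o(pn^2)$.
\end{proof}

\section{Containers for independent sets}\label{sec:containers}

Here we prove Lemma~\ref{lem:containers}. Following Campos and Samotij~\cite{CS},
we condition a random set on being independent together with $S$, and let the
container consist of the vertices that this conditioning hardly affects.
Part~\ref{item:sparse} then comes from a standard coupling.

\begin{proof}[Proof of Lemma~\ref{lem:containers}]
For $S\subseteq V$ define
\[
Z(S):=\Pr[S\cup V_q\text{ is independent}]\quad\text{and}\quad
f(S):=\{x\in V:Z(S\cup\{x\})\geq(1-\delta)Z(S)\}.
\]
Note that $S\subseteq f(S)$, and that
$Z(S)\geq\Pr[V_q=\emptyset]=(1-q)^{|V|}\geq\exp(-2q|V|)$ if $S$ is independent.

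For~\ref{item:cover}, start with $S=\emptyset$ and, as long as there is some
$x\in I\setminus f(S)$, add one such $x$ to $S$. Each step multiplies $Z(S)$ by
less than $1-\delta$. At the end we have $S\subseteq I\subseteq f(S)$ and
$\exp(-2q|V|)\leq Z(S)\leq\exp(-\delta|S|)$, so $|S|\leq2q|V|/\delta$.

For~\ref{item:sparse}, let $X$ have the distribution of $V_q$ conditioned on
$S\cup V_q$ being independent. Then $X$ contains no hyperedge, and
\begin{equation}\label{eq:marginal}
\Pr[x\in X]=q\,\frac{Z(S\cup\{x\})}{Z(S)}\geq(1-\delta)q
\qquad\text{for all }x\in f(S).
\end{equation}
On the other hand, let $x\in V$ and condition on any possible value $T$ of
$X\setminus\{x\}$. Then $S\cup T$ is independent, so $x\in X$ has conditional
probability $q$ if $S\cup T\cup\{x\}$ is independent, and $0$ otherwise. Writing
$V=\{x_1,\dots,x_N\}$ and averaging, we see that
$q_i:=\Pr[x_i\in X\mid X\cap\{x_1,\dots,x_{i-1}\}]$ is always at most $q$.

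Now take independent uniform variables $\xi_1,\dots,\xi_N\in[0,1]$. Generate $X$
one vertex at a time, including $x_i$ when $\xi_i<q_i$, and let
$Y:=\{x_i:\xi_i<q\}$. Then $X\subseteq Y$, and $Y$ is distributed as $V_q$. Every
hyperedge inside $Y\cap f(S)$ has a vertex outside $X$. Hence,
by~\eqref{eq:marginal},
\[
\Ex[\nu(f(S)_q)]\leq\Ex\big[|(Y\setminus X)\cap f(S)|\big]
=\sum_{x\in f(S)}\big(q-\Pr[x\in X]\big)\leq\delta q|V|.\qedhere
\]
\end{proof}

\section{Spread sets of cells}\label{sec:spread}

We finish with Lemma~\ref{lem:spread}. On a typical set of $R$ vertices, the cells
of $A$ determine exactly which pairs have equal colours, so Theorem~\ref{thm:ER}
produces a hyperedge there. This gives $\Omega(n^h)$ hyperedges in $A$, and the
deletion method finds many disjoint ones in $A_q$.

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
For a pair $e\notin U(A)$, let $(e,L_e)$ be the cell of $A$ over $e$. For distinct
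pairs $e,e'\notin U(A)$, say that $e$ \emph{obscures} $e'$ if $L_e$ is wide and
contains $\min L_{e'}$. Call a set of $R$ vertices \emph{good} if none of its
pairs is in $U(A)$ and none of its pairs obscures another.

We first show that at least half of all $R$-sets are good. Choose distinct
vertices $v_1,\dots,v_R$ uniformly at random. A given pair $v_iv_j$ lies in $U(A)$
with probability at most $\eps n^2/\binom n2\leq3\eps$. Next consider two distinct
pairs $e=v_iv_j$ and $e'=v_{i'}v_{j'}$, where we may assume $j\notin\{i',j'\}$,
and reveal all the vertices except $v_j$. If $e'\notin U(A)$, let
$J\in\cP_{v_i}$ be the interval containing $\min L_{e'}$. If $e$ obscures $e'$,
then $L_e$ is wide and meets $J$, and hence $L_e\subseteq J$ by the definition of
a cell. As $A$ is spread, this happens for at most $\lceil\eps n\rceil$ of the
$n-R+1$ choices of $v_j$, and so with probability at most $3\eps$. We have
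considered $\binom R2^2$ events in all, so $\{v_1,\dots,v_R\}$ fails to be good
with probability at most $3\eps\binom R2^2<1/2$.

Let $e\neq e'$ be pairs in a good set with $L_e\cap L_{e'}\neq\emptyset$. If both
intervals were wide, one would contain the minimum of the other. If exactly one
were wide, it would contain the other. As neither pair obscures the other, $L_e$
and $L_{e'}$ must be the same singleton. It follows that all colourings of the
good set that give each pair $e$ a colour from $L_e$ have the same colour classes.
By Theorem~\ref{thm:ER}, the set contains a copy of $H$ that is canonical under
one of these colourings, and hence under all of them.

Let $\cF$ be the family of copies $H'$ of $H$ that avoid $U(A)$ and for which
$\{(e,L_e):e\in E(H')\}$ is a hyperedge of $\cH_\cP$. We have shown that every
good set contains a member of $\cF$. So, with $c:=1/(2R^h)$,
\[
|\cF|\geq\frac12\binom nR\Big/\binom{n-h}{R-h}
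=\frac12\binom nh\Big/\binom Rh\geq cn^h.
\]

It remains to pass to $A_q$. Let $\mu:=n^hq^{e(H)}$, so that $\mu\geq qn^2$
by~\eqref{eq:m2}. For each $F\subseteq H$, there are $O(n^{2h-v(F)})$ ways to
choose two copies of $H$ in $K_n$ whose intersection is isomorphic to $F$. Using
\eqref{eq:m2} again, we get a constant $B=B(H)\geq1$ such that
\[
\sum_{\substack{H',H''\in\cF\\E(H')\cap E(H'')\neq\emptyset}}q^{e(H'\cup H'')}
\leq\sum_{\substack{F\subseteq H\\e(F)\geq1}}
O\left(\frac{\mu^2}{n^{v(F)}q^{e(F)}}\right)\leq\frac{B\mu^2}{qn^2}.
\]
Select each member of $\cF$ with probability $\theta:=cqn^2/(2B\mu)\leq1$,
independently of the others and of $A_q$. Keep the selected copies all of whose
cells lie in $A_q$. Then, for every two kept copies that share an edge, discard
one of them. The remaining copies give pairwise disjoint hyperedges in $A_q$, so
\[
\Ex[\nu(A_q)]\geq\theta c\mu-\theta^2\frac{B\mu^2}{qn^2}=\frac{c^2}{4B}\,qn^2.
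\]
The lemma follows with $\beta:=c^2/(4B)$.
\end{proof}

\end{document}
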